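\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tto}{\widetilde{o}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bl}{\bar{\ell}}
\newcommand{\hk}{\hat{k}}
\newcommand{\one}{\mathbf{1}}

\title{Two-sided Ramanujan bigraphs of all degrees in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

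\begin{document}
\maketitle

\begin{abstract}
We prove that for all degrees $2\le c<d$ and every sufficiently large admissible size, there is a simple $(c,d)$-biregular bipartite graph whose nontrivial singular values all lie between $\sqrt{d-1}-\sqrt{c-1}$ and $\sqrt{d-1}+\sqrt{c-1}$. This strengthens the main result of Gribinski and Marcus \cite{GM}, which gives only the upper bound, assumes that $c$ divides $d$, and allows multiple edges. It also answers a question of Evra, Feigon, Maurischat and Parzanchevski \cite{EFMP}. The proof adds one vertex at a time and controls a few traces of a Schur complement. The graphs have logarithmic girth, and they can be constructed deterministically in polynomial time, with an exponent that does not depend on the degrees.
\end{abstract}

\section{Introduction}

The spectrum of an unbalanced biregular tree has an inner edge as well as an outer one. Interlacing families produce finite graphs that respect the outer edge. We show that, for every pair of degrees, there are graphs that respect both, and that such graphs can be found in polynomial time.

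\subsection{Motivation}

Fix $2\le c\le d$. A \emph{$(c,d)$-bigraph} is a bipartite graph with $m$ vertices of degree $c$ on one side and $n$ vertices of degree $d$ on the other. It has $N=cm=dn$ edges. Its $m\times n$ biadjacency matrix $A$ has singular values
\[
\sqrt{cd}=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_n ,
\]
of which all but the first are called nontrivial. Feng and Li \cite{FL} showed that $\lambda_2\ge\sqrt{d-1}+\sqrt{c-1}-o(1)$ as $N\to\infty$. The positive spectrum of the $(c,d)$-biregular tree lies between $\sqrt{d-1}-\sqrt{c-1}$ and $\sqrt{d-1}+\sqrt{c-1}$, which suggests two definitions. Following \cite{EFMP}, a bigraph is \emph{weakly Ramanujan} if $\lambda_2\le\sqrt{d-1}+\sqrt{c-1}$, and \emph{Ramanujan} if
\begin{equation}\label{eq:ram}
\sqrt{d-1}-\sqrt{c-1}\le\lambda_n\le\lambda_2\le\sqrt{d-1}+\sqrt{c-1}.
\end{equation}
The two notions agree when $c=d$. When $c<d$, it is \eqref{eq:ram} that is equivalent to the Riemann hypothesis for the Ihara zeta function, and that yields the cutoff and pseudorandomness properties studied in \cite{EFMP}. That paper asks for which degrees there are infinitely many Ramanujan bigraphs.

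\subsection{Previous work}

The first regular Ramanujan graphs were arithmetic \cite{LPS,Mar,Mor}. Marcus, Spielman and Srivastava \cite{MSS1} proved that weakly Ramanujan bigraphs exist for all degrees, and Hall, Puder and Sawin \cite{HPS} extended their method to covers of any order. For $c=d$, multigraphs of all sizes were obtained in \cite{MSS4} and constructed in polynomial time by Cohen \cite{Coh}. Gribinski and Marcus \cite{GM} extended these two results to weakly Ramanujan multigraphs with $c\mid d$, with a running time whose exponent depends on the degrees. None of these arguments bounds $\lambda_n$ from below.

For $3\le c<d$, infinite families satisfying \eqref{eq:ram} were known only when $d-1=(c-1)^3$ and $c-1$ is a prime power \cite{BC,Bal,EFMP}. Up to an additive $\epsilon$, the condition holds for random bigraphs \cite{BDH} and can be achieved deterministically \cite{OW}.

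The case $c=2$ is the problem of nonbipartite $d$-regular Ramanujan graphs. Their existence for every $d$ follows from the edge universality theorem of Huang, McKenzie and Yau \cite{HMY}. A recent preprint of OpenAI \cite{OA} constructs them deterministically, in polynomial time with an exponent that may depend on $d$. Cohen and Maor \cite{CM} obtain regular multigraphs whose second eigenvalue is below the Ramanujan bound by order $N^{-2/3}$.

In method, the closest work is \cite{OA}. It pairs half-edges one at a time, updates a resolvent on the zero-sum vectors, and selects each pair by pessimistic estimators \cite{Rag}, including a high moment whose growth rate does not depend on its order. It then repairs both spectral edges by biased switchings. Sequential updates, estimators of this kind and a bias all appear below, and we do not claim these ideas as new. The differences are that our steps add vertices of arbitrary degree $c$, that the bias is applied during the process so that no repair is needed, and that no comparison with nonbacktracking path sums is used. Our equations for traces are in the spirit of the method of characteristics for random matrices \cite{SW}, and avoiding short cycles greedily is as in \cite{LS}.

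\subsection{Summary of the results and outline of the proof}

\begin{thm}\label{thm:main}
There are absolute constants $c_0,C_0>0$ with the following property. Let $2\le c\le d$ with $d\ge3$, and let $N$ be a sufficiently large common multiple of $c$ and $d$. Then there is a simple $(c,d)$-bigraph with $N$ edges and girth at least $c_0\log N/\log d$ such that
\begin{align}
\lambda_2&\le\sqrt{d-1}+\sqrt{c-1}-N^{-0.66},\label{eq:upper}\\
\lambda_n&\ge\sqrt{d-1}-\sqrt{c-1}+N^{-0.66}\qquad\text{if }c<d.\label{eq:lower}
\end{align}
A deterministic algorithm finds such a graph in $O_{c,d}(N^{C_0})$ bit operations.
\end{thm}

So the answer to the question of \cite{EFMP} is: all degrees. When $c=2$, the matrix $A^TA-dI$ is the adjacency matrix of a $d$-regular graph. This gives the following strengthening of the main theorem of \cite{OA}.

\begin{cor}
Let $d\ge3$. For all large $n$ with $dn$ even, one can construct in time $O_d(n^{C_0})$ a simple $d$-regular graph on $n$ vertices, of girth $\Omega_d(\log n)$, in which every eigenvalue except the largest has absolute value at most $2\sqrt{d-1}-\frac12(dn)^{-0.66}$.
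\end{cor}

\begin{rmk}
Some lower bound on $N$ is necessary. The only simple bigraph with $N=cd$ is $K_{c,d}$, which has $\lambda_n=0$. Our threshold depends on $c$ and $d$, and we have not estimated it. Below the threshold, the conclusion of \cite{GM} still holds without any divisibility assumption. Indeed, by \cite{HPS} a connected loopless multigraph has covers of every order whose new eigenvalues are at most the spectral radius of its universal cover. Applied to $K_{c/g,d/g}$ with edges of multiplicity $g=\gcd(c,d)$, this gives weakly Ramanujan multigraphs of every admissible size, and finitely many sizes can be handled by exhaustive search.
\end{rmk}

We start with the vertices of degree $d$, each carrying $d$ half-edges or \emph{stubs}, and we form the other vertices by gathering stubs into blocks of size $c$. Section~\ref{sec:schur} expresses \eqref{eq:upper} and \eqref{eq:lower} as conditions on inertia, involving matrices $K^+$ and $K^-$ indexed by the stubs. Forming a block replaces each matrix by a Schur complement. This is harmless as long as the entries indexed by the block are small. Once the Frobenius norms are small enough, all remaining blocks can be formed at once.

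Section~\ref{sec:bound} shows that we can reach that point. Under a random choice of block, $\tr K^2$ follows a logistic equation, and we start just on the side of its unstable fixed point from which it decays. Asking for a spectrum strictly inside that of the tree then makes $\tr K$ slightly nonzero, an error that would eventually disrupt the process. We remove it by biasing the choice of block during one window of time. The bias can act on $K^+$ and $K^-$ separately, because their mixed third moments have decayed by then while their pure third moments have not. All the estimates are collected in one potential, which the algorithm of Section~\ref{sec:alg} minimizes greedily.

\subsection{Notations}

The degrees are fixed and $N$ is large.
\begin{itemize}
\item We put $q=c-1$ and $p=d-1$. Signs $\sigma,\tau$ range over $\{+1,-1\}$ if $c<d$, and over $\{+1\}$ if $c=d$.
\item $J$ is the all ones matrix and $X=(J-I)/\sqrt q$, of size $c\times c$. Its eigenvalues are $\sqrt q$ and $-1/\sqrt q$. We have $X_{ii}=0$, $\tr X^2=c$ and $\tr X^3=c\gamma_q$, where $\gamma_t=(t-1)/\sqrt t$.
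\item For a set $S$ of $\ell$ stubs, $V_S\subset\R^S$ is the space of vectors with sum zero and $P$ is the orthogonal projection onto it. Operators on $V_S$ are viewed as $S\times S$ matrices with zero row and column sums. We write $\av M=\tr M/\ell$.
\item For a tuple $E=(a_1,\dots,a_c)$ in $S$, $I_E$ is the matrix with columns $e_{a_1},\dots,e_{a_c}$, and $M_E=I_E^TMI_E$.
\item $\|\cdot\|$ and $\|\cdot\|_F$ are the operator and Frobenius norms, $|\cdot|$ is the length of a vector, and $\|\cdot\|_2$ is the $L^2$ norm of a random variable.
\item $h\ge4$ is a large even absolute constant and $\omega=N^{1/h}$. The letter $C$ and the symbol $O(\cdot)$ stand for constants depending on $c,d,h$.
\item We write $x\lesssim y$ or $x=\tO(y)$ if $|x|\le C\omega^{C'}y$, where $C'$ is an absolute constant that does not depend on $h$. We write $x\ll y$ or $x=\tto(y)$ if $x\lesssim N^{-0.001}y$. This notation is used finitely often, and we choose $h$ so large that $x\ll y$ always implies $|x|\le y/\omega$.
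\end{itemize}

\section{Schur complements and inertia}\label{sec:schur}

\subsection{A criterion for the Ramanujan property}

Let $\Omega$ be a set of $N$ stubs, divided into $n$ \emph{groups} of size $d$. A partition of $\Omega$ into \emph{blocks} of size $c$ defines a $(c,d)$-biregular multigraph, with $A_{E,v}=|E\cap v|$ for a block $E$ and a group $v$. If $\cP$ partitions $S\subseteq\Omega$ into blocks, let $X_\cP$ be the block diagonal matrix with a copy of $X$ on each block. It preserves $V_S$.

\begin{defn}
The partition $\cP$ is \emph{good} for a symmetric operator $K$ on $V_S$ if $X_\cP^{-1}-K$ and $X_\cP^{-1}$ have the same inertia on $V_S$.
\end{defn}

Let $P_R$ be the orthogonal projection onto the vectors that are constant on groups. Put $\delta=N^{-0.33}$, $\alpha=(1+\delta)^{-1/2}$ and $\mu=C_1\delta^2$, and define on $V_\Omega$
\[
K_0^\sigma=\sigma\Big(\frac{\alpha}{\sqrt p}(dP_R-I)+\mu I\Big).
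\]

\begin{lemma}\label{lem:criterion}
If $C_1=C_1(c,d)$ is a large enough integer and $\cP$ is good for each $K_0^\sigma$, then the graph defined by $\cP$ satisfies \eqref{eq:upper} and \eqref{eq:lower}.
\end{lemma}

\begin{proof}
Let $P_L$ be the projection onto the vectors that are constant on blocks. Then $X_\cP^{-1}=(cP_L-qI)/\sqrt q$, so $X_\cP^{-1}-K_0^\sigma=M-\sigma y_2P_R$, where
\[
M=y_1P_L-y_0I,\qquad y_0=\sqrt q-\sigma\Big(\frac\alpha{\sqrt p}-\mu\Big),\qquad y_1=\frac c{\sqrt q},\qquad y_2=\frac{\alpha d}{\sqrt p}.
\]
We have $0<y_0<y_1$, since $pq>1$, and $p>q$ when $\sigma=-1$. Thus $M$ has the inertia of $X_\cP^{-1}$.

Let $U$ be the natural isometry from the zero-sum vectors in $\R^n$ onto $P_RV_\Omega$. Apply Lemma~\ref{lem:inertia} to both diagonal blocks of $\left(\begin{smallmatrix}M&U\\U^T&\sigma I/y_2\end{smallmatrix}\right)$. As $\cP$ is good, we find that $I/y_2-\sigma U^TM^{-1}U$ is positive definite. Now
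\[
M^{-1}=\frac{y_1}{y_0(y_1-y_0)}P_L-\frac1{y_0}I\quad\text{and}\quad U^TP_LU=\frac{A^TA}{cd}.
\]
Hence each nontrivial singular value satisfies $\sigma\lambda^2<\sigma F(\alpha,\mu)$, where
\[
F(\alpha,\mu)=\frac{cd}{y_1y_2}(y_1-y_0)(y_2+\sigma y_0)=\frac{\sqrt{pq}}\alpha\Big(\frac1{\sqrt q}+\frac{\sigma\alpha}{\sqrt p}-\sigma\mu\Big)\big(\alpha\sqrt p+\sigma\sqrt q+\mu\big).
\]
Finally, $F(\alpha,0)=p+q+\sigma\sqrt{pq}\,(\alpha+\alpha^{-1})=(\sqrt p+\sigma\sqrt q)^2+O(\delta^2)$, and
\[
\sigma\,\partial_\mu F(1,0)=-(\sqrt p+\sigma\sqrt q)(\sqrt{pq}-\sigma)<0.
\]
Since $\delta^2=N^{-0.66}$, a large $C_1$ gives the required margin.
\end{proof}

\subsection{Forming one block}

Let $K$ be symmetric on $V_S$, and let $E$ be a tuple of $c$ distinct stubs in $S$. Put $B=K_E$, and suppose that $\|B\|$ and $1/\ell$ are $o(1)$. With $Z=(I-J/\ell)^{-1}$, the projection onto $V_{S\setminus E}$ is $P'=P-PI_EZI_E^TP$. Define
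\begin{equation}\label{eq:update}
T=(Z^{-1}X^{-1}-B)^{-1},\qquad K'=P'\big(K+KI_ETI_E^TK\big)P'.
\end{equation}
Since $Z=I+O(1/\ell)$, the resolvent identity gives
\begin{equation}\label{eq:T}
T=X+XBX+XBTBX+O(1/\ell).
\end{equation}

\begin{lemma}\label{lem:step}
If a partition $\cP'$ of $S\setminus E$ is good for $K'$, then $\cP'\cup\{E\}$ is good for $K$. Moreover, if
\begin{equation}\label{eq:pos}
\sigma K+P/\sqrt p\succeq0,
\end{equation}
then $\sigma K'+P'/\sqrt p\succeq0$, and $|I_E^TKe_a|^2\le0.51$ for every stub $a$ with $K_{aa}=o(1)$.
\end{lemma}

\begin{proof}
The matrix $U=PI_EZ^{1/2}$ is an isometry onto the orthogonal complement of $V_{S\setminus E}$ in $V_S$. For $\cP=\cP'\cup\{E\}$ we have $X_\cP U=UX$. So in the decomposition $V_S=U\R^c\oplus V_{S\setminus E}$ we have $X_\cP=X\oplus X_{\cP'}$ and $K_{11}=Z^{1/2}BZ^{1/2}$, and \eqref{eq:update} reads
\[
K'=K_{22}+K_{21}(X^{-1}-K_{11})^{-1}K_{12}.
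\]
As $K_{11}=o(1)$, the matrix $X^{-1}-K_{11}$ has the inertia of $X^{-1}$. Its Schur complement in $X_\cP^{-1}-K$ is $X_{\cP'}^{-1}-K'$, so Lemma~\ref{lem:inertia} gives the first claim.

Let $G=\sigma K+P/\sqrt p\succeq0$. Then $G_{22}\succeq G_{21}G_{11}^{-1}G_{12}$, and therefore
\[
\sigma K'+P'/\sqrt p\succeq G_{21}\big(G_{11}^{-1}+\sigma(X^{-1}-K_{11})^{-1}\big)G_{12}.
\]
The middle factor is $\sqrt p\,I+\sigma X+o(1)$, which is positive definite. Lastly, $|I_E^TGe_a|^2\le G_{aa}\|G_E\|\le1/p+o(1)$ and $p\ge2$. This proves the last claim for $a\notin E$, and for $a\in E$ it follows from $\|B\|=o(1)$.
\end{proof}

The matrices $K_0^\sigma$ satisfy \eqref{eq:pos}. Hence so does every matrix obtained from them by such updates.

\subsection{Forming the last blocks}

\begin{lemma}\label{lem:finish}
Suppose that $c\mid\ell$ and $\|K^\sigma\|_F^4=o(\ell)$ for each $\sigma$. Then a uniformly random partition $\cP$ of $S$ into blocks has $\E\sum_\sigma\|K^\sigma X_\cP K^\sigma\|_F^2=o(1)$. Any partition for which this sum is $o(1)$ is good for each $K^\sigma$.
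\end{lemma}

\begin{proof}
Put $M=K^2$ and $F=\tr M$, so that $\|M\|_F\le F$. We have
\[
\E\|KX_\cP K\|_F^2=\sum_{a,b,a',b'}\E\big[(X_\cP)_{ab}(X_\cP)_{a'b'}\big]M_{ba'}M_{b'a}.
\]
The terms with $\{a,b\}=\{a',b'\}$ have coefficient $O(1/\ell)$ and contribute $O(F^2/\ell)$. All other coefficients are $O(1/\ell^2)$, and the coefficient is the same for all quadruples of distinct stubs. The sum of $M_{ba'}M_{b'a}$ over all quadruples is zero. By Cauchy--Schwarz, the sum of its absolute value over the quadruples with a repeated stub is $O(\ell F^2)$. So the total is $O(F^2/\ell)=o(1)$.

If $KX_\cP K=o(1)$, then $\|(X_\cP K)^2\|<1$. Thus $X_\cP^{-1}-tK$ is invertible for $0\le t\le1$, and its inertia does not depend on $t$.
\end{proof}

\section{Ramanujan bound}\label{sec:bound}

A \emph{state} consists of the blocks formed so far, the set $S$ of the $\ell$ remaining stubs, and the matrices $K^\sigma$ obtained from $K_0^\sigma$ by \eqref{eq:update}. We omit the sign when it does not matter, and we write $R_a=(K^2)_{aa}$. A prime on $K$, $R_a$ or a potential denotes its value after the next block is formed. Throughout, $N^{0.44}/2\le\ell\le N$.

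\subsection{The potential}

Let $\ell_1=N^{0.76}+O(1)$ be a multiple of $c$. The \emph{window} is the range $\ell_1<\ell\le2\ell_1$. Put $\Gamma_0=N^{0.315}$ for $\ell>\ell_1$ and $\Gamma_0=N^{1/3}$ for $\ell\le\ell_1$. Put $\theta=N^{0.1}$ in the window and $\theta=0$ outside it. Further, let
\begin{gather*}
\bl=\ell+\delta N,\qquad s=\ell/\bl,\qquad\Gamma=\Gamma_0s,\qquad\kappa=\Gamma^2/\ell,\\
\eta=N^{-0.12},\qquad\phi=N^{0.24}/\bl,\qquad\phi_1=N^{0.24}/\ell,\qquad\beta^2=N^{0.25}/\bl.
\end{gather*}
Here $s$ will be the approximate value of $\av{K^2}$, $\Gamma$ will bound $\|K\|$, and $\beta$ will bound a typical diagonal entry.

\begin{lemma}\label{lem:par}
We have
\begin{gather}
1\ll\Gamma,\qquad\sqrt\kappa\ll\sqrt{s(1-s)},\qquad(1+\theta)\ell^{-1/2}\lesssim\sqrt\phi\ll\beta\ll\eta,\qquad\theta\eta\ll1,\label{eq:P1}\\
\beta^2\ll\Gamma/\ell,\qquad\beta\sqrt s\ll\kappa,\qquad\sqrt{s\ell}\ll\Gamma^2,\qquad Ns^3/\ell\ll\Gamma^2/\sqrt\ell,\label{eq:P2}\\
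\eta+\sqrt{\phi_1}+\sqrt\kappa+\theta\kappa+\beta^2\Gamma+\sqrt{\phi_1}\,\beta\Gamma+\sqrt{\ell\phi\phi_1}\ll(1-s)^{0.3}.\label{eq:P3}
\end{gather}
\end{lemma}

\begin{proof}
We use $N^{0.67}\le\bl\le2N$, $1-s=N^{0.67}/\bl$ and $s\ge N^{-0.23}/4$. Then \eqref{eq:P1} follows by substitution, as $\kappa=\Gamma_0^2N^{-0.67}s(1-s)$. For \eqref{eq:P2},
\[
\frac{\beta^2\ell}\Gamma=\frac{N^{0.25}}{\Gamma_0},\qquad
\frac{\beta\sqrt s}\kappa=\frac{N^{0.125}\,\bl}{\Gamma_0^2\sqrt\ell}\le CN^{-0.005},\qquad
\frac{Ns^3}{\Gamma^2\sqrt\ell}\le\frac N{\Gamma_0^2\bl^{1/2}}\le CN^{-1/600},
\]
and the third inequality follows from the second because $\ell^{-1/2}\le\beta$. In \eqref{eq:P3}, the right side is at least $N^{-0.099}/2$, while $\eta$ and $\sqrt{\phi_1}$ are $O(N^{-0.1})$. The term $\sqrt\kappa$ is covered by \eqref{eq:P1}. In the window, $\theta\kappa=O(N^{-0.03})$ and the right side has order $N^{-0.027}$. The last three terms are at most $N^{-0.08}\sqrt{1-s}$.
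\end{proof}

The potential has three parts.

\paragraph{Traces.}
A \emph{word} is a product $w=K^{\sigma_1}\cdots K^{\sigma_r}$, of length $|w|=r$. We track all words of length at most $3$ and the words $(K^\sigma)^4$. Let
\[
\rho_{\sigma\tau}(\ell)=\frac{\ell}{\ell+(\sigma\tau(1+\delta)-1)N},\qquad\chi(\ell)=\min\{1,\max\{0,\ell/\ell_1-1\}\}.
\]
Then $\rho_{\sigma\sigma}=s$, $-2s\le\rho_{+-}<0$, and $\ell\,d\rho/d\ell=\rho(1-\rho)$ for each of these functions $\rho$. The \emph{target} for $\tr w$ is
\[
\Theta_w(\ell)=\begin{cases}
\sigma_1\mu Ns\chi&r=1,\\
\ell\rho_{\sigma_1\sigma_2}&r=2,\\
\rho_{\sigma_1\sigma_2}\rho_{\sigma_2\sigma_3}\rho_{\sigma_3\sigma_1}\big((\gamma_q+\sigma_1\sigma_2\sigma_3\gamma_p)N-\gamma_q\ell\big)&r=3,\\
0&r=4.
\end{cases}
\]
We put $\Phi_w=(\tr w-\Theta_w)^2/\Gamma^{2r}$.

\paragraph{Diagonal entries.}
For each sign we consider two families $(x_a)_{a\in S}$, each with two parameters:
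\begin{align*}
\text{(I)}\quad&x_a=K_{aa},&H&=\beta^2,&L&=\eta;\\
\text{(II)}\quad&x_a=R_a-1,&H&=\omega(1-s)^{0.6},&L&=\omega^4.
\end{align*}
In both cases $\omega^7H\le L^2$. Let $\vartheta(x)=1+(x/L)^{h-2}$ and $\psi(x)=x^2\vartheta(x)$, and put
\[
\Psi_x=\frac1{\ell H}\sum_{a\in S}\psi(x_a).
\]

\paragraph{Distances.}
For distinct $a,b\in S$, let $\dist(a,b)\in\{0,1,\dots,\infty\}$ be the least number of blocks on a path of the current graph from the group of $a$ to the group of $b$. Put $\zeta=1/(100cd)$, $D_{ab}=\zeta^{1+\dist(a,b)}$ and $D_{aa}=0$. At most $d(cd)^j$ stubs are at distance $j$ from $a$, so $D_a:=\sum_bD_{ab}\le2d\zeta$. Let
\[
\Xi=\frac{(N/\ell)^{1.9}}{\omega N}\sum_{a\in S}D_a .
\]

\medskip
The potential is $\Phi=\sum_w\Phi_w+\sum_x\Psi_x+\Xi$. In the initial state $\Phi=o(1)$. Indeed, for $r=1,2,3,4$ the deviation $\tr w-\Theta_w$ is $O(N^{0.01})$, $O(1)$, $O(N^{0.67})$ and $O(N)$ respectively. Also $K_{aa}=O(\delta^2)$, $R_a-1=O(\delta)$ and $\Xi\le1/\omega$.

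\begin{defn}
A tuple $E=(a_1,\dots,a_c)$ in $S$ is \emph{admissible} if, for all $i\ne j$ and each sign,
\[
a_i\ne a_j,\qquad D_{a_ia_j}\le1/\omega,\qquad|K_{a_ia_j}|\le\eta,\qquad\sum_{a\in S}K_{aa_i}^2K_{aa_j}^2\le\eta^2.
\]
\end{defn}

\begin{prop}\label{prop:main}
Suppose that $\ell>N^{0.44}$ and $\Phi\le1$. Let $E$ be a random tuple whose entries are uniform on $S$ and $4$-wise independent. Then some admissible tuple in the support of $E$ gives $\Phi'\le\Phi+C\omega^{-1/2}/\ell$.
\end{prop}

The next four subsections prove this proposition. The symbol $\E$ refers to the tuple $E$. Whenever we use independence, at most four of its entries are involved.

We first record what $\Phi\le1$ implies. From the $\Phi_w$ and \eqref{eq:P1},
\begin{equation}\label{eq:C1}
\|K\|^4\le\tr K^4\le\Gamma^4,\qquad\av{K^2}=s+O(\kappa),\qquad\av K\ll\ell^{-1/2}.
\end{equation}
For the last bound, note that $\Theta_K=O(N^{0.34})$ and that $\Theta_K=0$ for $\ell\le\ell_1$. From the $\Psi_x$ we get $|x_a|^h\le\ell HL^{h-2}\le NL^h$, so
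\begin{equation}\label{eq:C2}
|K_{aa}|\le\omega\eta,\qquad R_a\le\omega^6,\qquad\frac1\ell\sum_aK_{aa}^2\le\beta^2.
\end{equation}
In particular $\|B\|\lesssim\eta$ for every admissible tuple, so Lemma~\ref{lem:step} applies to it. By H\"older's inequality, a word $M$ of length $j\ge2$ satisfies
\begin{equation}\label{eq:C3}
\begin{gathered}
\|M\|_F\le\Gamma^j,\qquad|M_{ab}|\le\Gamma^{j-2}\max_\sigma\max\{R^\sigma_a,R^\sigma_b\},\\
\av M\lesssim\Gamma^{j-1}/\sqrt\ell\quad(j\ge3),\qquad|\tr M|\le\Gamma^j\quad(j\ge4).
\end{gathered}
\end{equation}

\subsection{A biased choice of block}

Let $\cA$ be the event that $E$ is admissible. By Markov's inequality and \eqref{eq:C1}--\eqref{eq:C2},
\[
\mathbb P(\cA^c)\lesssim\frac1\ell+\frac s{\eta^2\ell}\lesssim\phi,\qquad\mathbb P(\cA^c\mid a_i)\lesssim\frac1{\eta^2\ell}=\phi_1.
\]
Outside the window put $\theta_\tau=0$. Inside it, define the numbers $\theta_\tau$ by the linear equations
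\begin{equation}\label{eq:theta}
\frac2{\ell^2}\sum_\tau\theta_\tau\tr(K^\tau K^\sigma K^\sigma)=\frac{\sigma\mu Ns}{\ell_1}\qquad\text{for each }\sigma.
\end{equation}
In the window $s=1-o(1)$, $\rho_{+-}=o(1)$ and $\Gamma^3=o(N)$. So $\tr(K^\tau K^\sigma K^\sigma)/N$ is $o(1)$ if $\tau\ne\sigma$, and is $\gamma_q+\sigma\gamma_p+o(1)$ if $\tau=\sigma$. We have $\gamma_q+\gamma_p>0$, and $\gamma_q-\gamma_p<0$ when $c<d$. Hence \eqref{eq:theta} has a unique solution, and $\theta_\tau=O(\theta)$. Put
\[
f=-\sum_\tau\theta_\tau\tr(XK^\tau_E).
\]
Only off-diagonal entries of $K_E^\tau$ occur in $f$. Thus $\E f=0$, $\E[f^2\mid a_i]\lesssim\theta^2/\ell\lesssim\phi$, and $f=O(\theta\eta)=o(1)$ on $\cA$.

Let $\tE$ denote expectation for the probability measure with density
\[
1+g=\frac{(1+f)\one_\cA}{\E[(1+f)\one_\cA]}.
\]
By Cauchy--Schwarz the denominator is $1+\tO(\phi)$. So $g-f=\tO(\phi)$ on $\cA$, while $g=-1$ off $\cA$. It follows that
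\begin{equation}\label{eq:g}
g\le o(1),\qquad\E g^2+\E|g-f|\lesssim\phi,\qquad\E\big[g^2+|g-f|\;\big|\;a_i\big]\lesssim\phi_1.
\end{equation}
We will show that $\tE\Phi'\le\Phi+C\omega^{-1/2}/\ell$.

\subsection{Traces}

\begin{lemma}\label{lem:traces}
For each tracked word, $\tE\Phi_w'\le\Phi_w+\tto(1/\ell)$.
\end{lemma}

\begin{proof}
Write $w=K_1\cdots K_r$, with indices modulo $r$, and let $B_i,T_i$ correspond to $K_i$. Let $\Delta$ be the increment of $\tr w$. By \eqref{eq:update},
\[
\tr w+\Delta=\tr\prod_{i=1}^r\big(K_i+K_iI_ET_iI_E^TK_i\big)\big(I-I_EZI_E^T\big).
\]

\emph{Step 1: expansion.} Multiplying out expresses $\Delta$ as a sum of terms
\[
(-1)^{t'}\tr\big(Y_1(M_1)_E\cdots Y_j(M_j)_E\big),\qquad j=t+t'\ge1.
\]
Here $t$ of the $Y_i$ are matrices $T$, the other $t'$ equal $Z$, and the $M_i$ are nonempty words of total length $r+t$. One may picture a $T$ as cutting the cyclic word $w$ through a letter, which is doubled, and a $Z$ as cutting it between two letters.

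Call a factor $M_i$ \emph{short} if it has length one and \emph{long} otherwise. Let $R$ be the largest of the numbers $R^\sigma_{a_i}$, and let $b=\max_i\|B_i\|$. Then $R\lesssim1$, $\E R\lesssim s$ and $\|b\|_2\lesssim\beta$. A short factor has norm at most $b$. By \eqref{eq:C3}, a long factor has norm at most $CR\,\Gamma^{|M_i|-2}$.

If a term has $j_0$ short factors, the sum of $|M_i|-2$ over its long factors is $r-t-2t'+j_0$. We call this its \emph{excess}. Suppose the term has a long factor and is not one of the $r$ terms with $t=1$, $t'=0$. Then its excess is at most $r-2$. Indeed, if $t'\ge1$ we use $j_0\le t+t'-1$, and if $t'=0$ then $j_0=0$ and $t\ge2$. A term with no long factor is $O(b^2)$, except for $-\tr(ZB_1)$ when $r=1$.

Let $w_i=K_iK_{i+1}\cdots K_{i+r}$. By \eqref{eq:T}, on $\cA$ we obtain
\begin{equation}\label{eq:expand}
\Delta=Q_0+Q_1+Q_2+\tO\big((b^2+1/\ell)\Gamma^{r-1}+(b+1/\ell)R\,\Gamma^{r-2}\big),
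\end{equation}
where
\[
Q_0=\sum_i\tr\big(X(w_i)_E\big),\qquad Q_1=\sum_i\tr\big(XB_iX(w_i)_E\big).
\]
For $r=1$ we put $Q_2=-\tr B_1$. For $r\ge2$, $Q_2$ is the sum of the other terms with no short factor, with each $T$ replaced by $X$ and each $Z$ by $I$. These expressions make sense for every tuple, they are all $\tO(\Gamma^{r-1})$, and
\[
\|Q_0\|_2\lesssim\Gamma^{r+1}/\ell,\qquad\|Q_1+Q_2\|_2\lesssim\beta\Gamma^{r-1}+\sqrt s\,\Gamma^{r-2}.
\]
From \eqref{eq:P1} and \eqref{eq:P2} we get
\begin{equation}\label{eq:var}
\tE\Delta^2\ll\Gamma^{2r}/\ell.
\end{equation}

\emph{Step 2: the mean.} Call a quantity \emph{negligible} if it is $\tto(\Gamma^r/\ell)$. The mean of the error in \eqref{eq:expand}, as well as $\E[f(Q_1+Q_2)]$ and $\E[(g-f)(Q_0+Q_1+Q_2)]$, are all
\[
\tO\big(\beta^2\Gamma^{r-1}+\beta\sqrt s\,\Gamma^{r-2}\big),
\]
which is negligible by \eqref{eq:P2}. As $\E Q_0=0$, it remains to compute $\E fQ_0+\E Q_1+\E Q_2$. We use Lemma~\ref{lem:average}. It gives
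\[
\E fQ_0=-\frac{2c}{\ell^2}\sum_{\tau,i}\theta_\tau\tr(K^\tau w_i),\qquad
\E Q_1=c\sum_i\av{K_i}\av{w_i}+\tO\big(\sqrt\kappa\,\Gamma^r/\ell\big).
\]
For $r\ge2$ the first is $O(\theta\kappa\Gamma^r/\ell)$, and both are negligible by \eqref{eq:P3}, \eqref{eq:C1} and \eqref{eq:C3}. For $r=1$, \eqref{eq:theta} gives $\E fQ_0=-c\sigma_1\mu Ns\dot\chi$, where $\dot\chi$ is the left derivative of $\chi$, and we have $\E Q_2=-c\av{K_1}$.

Now consider $Q_2$ for $r\ge2$. The terms consisting of a single $Z$ contribute $-rc\av w$. A term with $t=2$, $t'=0$ contributes $c\av{M_1}\av{M_2}$, with the negligible error $O(\Gamma^{r+2}/\ell^2)$. For $r=2$ there are no other terms.

For $r=3$ the other terms have $(t,t')=(3,0)$ or $(1,1)$, and all their factors have length two. An off-diagonal entry of such a factor has $L^2$ norm at most $\kappa$, which is negligible. So we may keep only the diagonal entries. The terms with $(t,t')=(1,1)$ then vanish, because $X_{ii}=0$. The term with $t=3$ gives $c\gamma_q\prod_i\av{K_iK_{i+1}}$.

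For $r=4$ the terms with $t=2$, $t'=0$ give $4c\av{K^2}\av{K^4}+2c\av{K^3}^2$. We have $\av{K^3}\lesssim(Ns^3+\Gamma^3)/\ell\ll\Gamma^2/\sqrt\ell$, so the second summand is negligible. Each remaining term has excess at most one, so it is $\tO(R+\|(K^3)_E\|)$. Since $(K^3)_{aa'}^2\le R_a(K^4)_{a'a'}$, its mean is $\tO\big(s+\sqrt{s\Gamma^4/\ell}\big)$, which is negligible by \eqref{eq:P2}.

Altogether $\tE\Delta=cF_w+\tto(\Gamma^r/\ell)$, where
\[
F_w=\begin{cases}
(\av{K_1^2}-1)\av w-\sigma_1\mu Ns\dot\chi&r=1,\\
\av w^2-2\av w&r=2,\\
\big(\sum_i\av{K_iK_{i+1}}-3\big)\av w+\gamma_q\prod_i\av{K_iK_{i+1}}&r=3,\\
4(\av{K^2}-1)\av w&r=4.
\end{cases}
\]

\emph{Step 3: comparison with the target.} Replace every normalized trace in $F_w$ by its target divided by $\ell$. Using $\ell\,d\rho/d\ell=\rho(1-\rho)$, one checks that the result is exactly $-d\Theta_w/d\ell$. On $(\ell-c,\ell)$ the second derivative of $\Theta_w$ is $O(1/\ell)$ for $r\le2$ and $O(Ns^3/\ell^2)$ for $r=3$, so it is negligible.

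Words of length two have normalized traces within $\kappa$ of their targets. Also $\kappa\av w$ is negligible for $r\ne2$, and $\kappa^2$ is negligible for $r=2$. So the deviation $e=\tr w-\Theta_w$ and its next value $e'$ satisfy
\[
\tE e'=(1+c\Lambda/\ell)\,e+\tto(\Gamma^r/\ell).
\]
Here $\Lambda$ equals $s-1$, $2\rho_{\sigma_1\sigma_2}-2$, $\sum_i\rho_{\sigma_i\sigma_{i+1}}-3$ or $4(s-1)$, for $r=1,2,3,4$ respectively. In each case $\Lambda$ is bounded and at most $r(s-1)$. Meanwhile $\Gamma^r$ is multiplied by at least $1+cr(s-1)/\ell-O(\ell^{-2})$. Since $|e|\le\Gamma^r$, the lemma follows from \eqref{eq:var} and the inequality $\tE e'^2\le(\tE e')^2+\tE\Delta^2$.
\end{proof}

\subsection{Diagonal entries}

\begin{lemma}\label{lem:diag}
For each family of type (I) or (II), $\tE\Psi_x'\le\Psi_x+C\omega^{-1/2}/\ell$.
\end{lemma}

\begin{proof}
For $a\in S$ let $k=I_E^TKe_a$ and $\hk=I_E^TK^2e_a$. Their entries are $\tO(1)$, and $\E k_i^2=R_a/\ell$, $\E\hk_i^2\lesssim\kappa$. On $\cA$ we have $|k|^2\le0.51$ by Lemma~\ref{lem:step}.

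Let $\xi$ and $\hat\xi$ be the largest absolute values of an off-diagonal entry of $B$ and of $(K^2)_E$. Let $\xi_i^2$ be the sum of the squares of all entries of $B$ except $B_{ii}$. Then
\begin{equation}\label{eq:xi}
\E[\xi^2\mid a_i]\lesssim1/\ell,\qquad\E[\hat\xi^2\mid a_i]\lesssim\kappa,\qquad\E[\xi_i^2\mid a_i]\lesssim\beta^2.
\end{equation}
Because $X_{ii}=0$, every vector $y$ satisfies $|BXy|\le C\sum_i|y_i|\xi_i$.

For $a\notin E$, put $v=Tk+(I+TB)\one/(\ell-c)$. Then \eqref{eq:update} gives $K'e_a=P'K(e_a+I_Ev)$, and so
\begin{align}
K'_{aa}-K_{aa}&=k^Tv+\one^T(k+Bv)/(\ell-c)\notag\\
&=k^TTk+O(|k|/\ell+\ell^{-2}),\label{eq:U1}\\
R_a'-R_a&=2v^T\hk+v^T(K^2)_Ev-(k+Bv)^TZ(k+Bv)\label{eq:U2exact}\\
&=2k^TT\hk+k^T\big(X(K^2)_EX-I\big)k+\tO\big(\eta|k|^2+(|k|+|\hk|)/\ell+\ell^{-2}\big).\label{eq:U2}
\end{align}
Let $\Delta_a$ be the increment of $x_a$ if $a\notin E$, and let $\Delta_a=0$ if $a\in E$.

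\emph{Step 1: the mean increment.} Let $(y,\Upsilon)$ be either $(k,1)$ or $(\hk,\Gamma)$, so that $\E y_i^2\lesssim\Upsilon^2/\ell$. By \eqref{eq:T}, on $\cA$,
\[
k^TTy=k^TXy+k^TXBXy+O\big(|BXk|\,|BXy|+|k|\,|y|/\ell\big).
\]
By \eqref{eq:xi} and Cauchy--Schwarz, the error has mean $\tO(\beta^2\Upsilon/\ell)$.

Note that $yk^T=M_E$, where $M$ is $Ke_ae_a^TK$ or $K^2e_ae_a^TK$, and $\|M\|_F\lesssim\Upsilon$. So Lemma~\ref{lem:average} and \eqref{eq:C1} give $\E k^TXy=0$ and $\E k^TXBXy\lesssim\Upsilon\ell^{-3/2}$. To pass from $\E$ to $\tE$ we use \eqref{eq:g}:
\begin{align*}
\E[g\,k^TXBXy]&\lesssim\big\|g|k|\big\|_2\,\big\||BXy|\big\|_2\lesssim\sqrt{\phi_1}\,\beta\Upsilon/\ell,\\
\E[g\,k^TXk]&\lesssim\sqrt\phi/\ell,\\
\E[f\,k^TX\hk]&=-\frac{2c}{\ell^2}\sum_\tau\theta_\tau(KK^\tau K^2)_{aa}\lesssim\theta\kappa/\ell,\\
\E[(g-f)\,k^TX\hk]&\lesssim\sum_i\|k_i\|_2\,\Big\|\E\big[|g-f|\;\big|\;a_i\big]\Big\|_2\lesssim\sqrt{\phi\phi_1/\ell}.
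\end{align*}
In the same way,
\[
\tE\,k^T\big(X(K^2)_EX-I\big)k=cR_a(\av{K^2}-1)/\ell+\tO\big((\kappa+\sqrt{\phi_1})/\ell\big).
\]

We must also discard the event $a\in E$, which has probability $O(1/\ell)$. If $a=a_i$ and $E$ is admissible, then $k=Be_i$. So the main terms of \eqref{eq:U2} are $\tO(\eta)$. Also $k^TTk\lesssim\eta(\xi_i+1/\ell)$, because $T_{ii}=O(\xi_i+1/\ell)$. This event therefore contributes $\tO(\eta\beta/\ell)$ in case (I) and $\tO(\eta/\ell)$ in case (II).

Collecting terms and using \eqref{eq:P1} and \eqref{eq:P3}, we get
\[
\ell\,\tE\Delta_a=\tto(\sqrt H)\quad\text{in case (I)},\qquad
\ell\,\tE\Delta_a=cR_a(\av{K^2}-1)+\tto(\sqrt H)\quad\text{in case (II)}.
\]
Let $\dot\psi$ be the derivative of $\psi$. Since $|\dot\psi(x)|\le2|x|+h\psi(x)/L$ and $\Psi_x\le1$, we have $\sum_a|\dot\psi(x_a)|\le C\ell\sqrt H$. In case (II) we have $0\le1-\av{K^2}\le2(1-s)\le2\sqrt{H/\omega}$. So the main term of $\dot\psi(x_a)\tE\Delta_a$ can be positive only if $x_a<0$, and then $R_a<1$. In both cases, therefore,
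\begin{equation}\label{eq:drift}
\sum_a\dot\psi(x_a)\,\tE\Delta_a\le C\omega^{-1/2}H.
\end{equation}

\emph{Step 2: the main jump and the remainder.} Write $\Delta_a=u_a+z_a$, where $u_a=0$ for $a\in E$, and otherwise
\[
u_a=\frac1q\sum_{i\ne j}k_i^2x_{a_j}.
\]
We claim that
\begin{equation}\label{eq:z}
\tE\sum_az_a^2\big(\vartheta(x_a)+\vartheta(z_a)\big)\ll H.
\end{equation}
We will use $\sum_a(x_a/L)^{h-2}\le\ell H/L^2$, which gives $\sum_a\vartheta(x_a)\le2\ell$.

In case (I), $T_{ii}=\frac1q\sum_{j\ne i}B_{jj}+O(\xi+\xi_i^2+1/\ell)$. So by \eqref{eq:U1},
\[
|z_a|\le C\Big(\sum_{i\ne j}|k_ik_j|+\sum_ik_i^2(\xi+\xi_i^2)+|k|/\ell+\ell^{-2}\Big).
\]
Admissibility gives $|z_a|\le C\eta$, and so $\vartheta(z_a)\le C$. By \eqref{eq:xi} we have $\ell\,\tE z_a^2\lesssim1/\ell+\eta^2\beta^2\ll H$. This proves \eqref{eq:z} in case (I).

In case (II), \eqref{eq:U2} and \eqref{eq:T} give
\[
z_a\lesssim\sum_{i\ne j}|k_i|\big(|k_j|+|\hk_j|\big)+|k|(\eta+\hat\xi)+1/\ell.
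\]
Square this and average. We use \eqref{eq:xi} and $\sum_aK_{ab}^2\lesssim1$, $\sum_a(K^2)_{ab}^2\lesssim\Gamma^2$. In the first sum, at least one of $a_i,a_j$ remains free after conditioning on a single entry of $E$. Thus, for every $a$ and every index $j$,
\[
\ell\,\E[\one_\cA z_a^2]\lesssim\kappa+\eta^2,\qquad\E\Big[\one_\cA\sum_az_a^2\;\Big|\;a_j\Big]\lesssim\kappa+\eta^2.
\]
By \eqref{eq:P3}, $\kappa+\eta^2\ll H$. The exact formula \eqref{eq:U2exact} shows that $|z_a|\le C(1+R_a+\sum_jR_{a_j})$, with no power of $\omega$. Hence $\vartheta(z_a)\le C\big(\vartheta(x_a)+\sum_j\vartheta(x_{a_j})\big)$, and \eqref{eq:z} follows.

\emph{Step 3: conclusion.} Young's inequality gives $(x+y)^h\le x^h+hx^{h-1}y+Cx^{h-2}y^2+2y^h$ for all real $x,y$. Taking $y=u+z$, we get
\[
\psi(x+u+z)\le\psi(x)+\dot\psi(x)(u+z)+1.05u^2+\frac{4u^h}{L^{h-2}}+C\Big(\frac xL\Big)^{h-2}u^2+Cz^2\big(\vartheta(x)+\vartheta(z)\big).
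\]
Since $|k|^2\le0.51$ and $h\ge4$, Jensen's inequality gives
\[
1.05u_a^2+\frac{4u_a^h}{L^{h-2}}\le\frac{0.54}q\sum_{i\ne j}k_i^2\psi(x_{a_j}).
\]
The sum of the right side over $a$ has $\tE$-mean at most $0.55\,cs\,H\Psi_x$. It is important that this coefficient does not grow with $h$. The same inequality gives $\tE u_a^2\le C\omega^6H/\ell$, so
\[
\sum_a(x_a/L)^{h-2}\,\tE u_a^2\le C\omega^6H^2/L^2\le CH/\omega.
\]
Finally, the stubs of $E$ leave $S$. By \eqref{eq:g}, this removes $(1+\tO(\sqrt{\phi_1}))\,cH\Psi_x$ from the sum on average. With \eqref{eq:drift} and \eqref{eq:z}, we obtain
\[
\tE\sum_{a\in S\setminus E}\psi(x_a+\Delta_a)\le\Big(1-\frac c\ell+\frac{0.55\,cs}\ell\Big)\ell H\Psi_x+C\omega^{-1/2}H.
\]
In both cases, $\ell H$ is multiplied by at least $1-c/\ell+0.6\,cs/\ell-O(\ell^{-2})$ in this step. The lemma follows.
\end{proof}

\subsection{Distances and proof of existence}

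\begin{lemma}\label{lem:dist}
$\tE\,\Xi'\le\Xi$.
\end{lemma}

\begin{proof}
A shortest path passes through the new block at most once. So the new value of $D_{ab}$ is at most $D_{ab}+\sum_{i\ne j}D_{aa_i}D_{a_jb}$. Thus $D=\sum_aD_a$ increases by at most
\[
-2\sum_iD_{a_i}+\sum_{i\ne j}D_{a_ia_j}+\sum_{i\ne j}D_{a_i}D_{a_j}.
\]
The last sum is at most $0.02\sum_iD_{a_i}$. By \eqref{eq:g}, $\tE D_{a_i}=(1+o(1))D/\ell$ and $\tE D_{a_ia_j}\le2D/\ell^2$. So the new value of $D$ has mean at most $(1-1.9c/\ell)D\le(1-c/\ell)^{1.9}D$.
\end{proof}

Lemmas~\ref{lem:traces}, \ref{lem:diag} and \ref{lem:dist} together prove Proposition~\ref{prop:main}.

\begin{proof}[Proof of the existence claim in Theorem~\ref{thm:main}]
Start from $K_0^\sigma$ and apply Proposition~\ref{prop:main} as long as $\ell>N^{0.44}$. The potential starts at $o(1)$ and increases by $O(\omega^{-1/2}\log N)=o(1)$ in total, so it never exceeds $1$.

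When this first stage ends, $\ell=N^{0.44}+O(1)$, and \eqref{eq:C1} gives
\[
\|K^\sigma\|_F^4\le(2\ell s)^2=O(N^{0.42})=o(\ell).
\]
Lemma~\ref{lem:finish} supplies the remaining blocks. By Lemma~\ref{lem:step}, the whole partition is good for each $K_0^\sigma$. Lemma~\ref{lem:criterion} now gives \eqref{eq:upper} and \eqref{eq:lower}.

It remains to bound the girth. At the end of the first stage, $\Xi\le1$ gives $D_{ab}\le\omega N^{-0.064}\le1/\omega$ for all remaining stubs $a,b$. Consider a cycle, counting a double edge as a cycle of length two. If it contains a block from the second stage, then it contains a path of the first-stage graph joining two distinct remaining stubs. Otherwise, the part of it outside its most recent block joins two stubs of that block, which was admissible. In both cases the cycle has length at least $2j$, for some $j$ with $\zeta^j\le1/\omega$. So the girth is at least $2\log N/(h\log(100cd))$. In particular the graph is simple.
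\end{proof}

\section{Polynomial time algorithm}\label{sec:alg}

\subsection{Description of the algorithm}

Lemma~\ref{lem:fourwise} gives a $4$-wise independent uniform tuple whose support has size $O(\ell^4)$. The algorithm has two stages.
\begin{enumerate}
\item While $\ell>N^{0.44}$, list the admissible tuples in this support. Compute $\Phi'$ for each of them, and form a block for which it is smallest.
\item Obtain a random partition $\cP$ of the remaining stubs by ordering them at random and cutting the list into consecutive blocks. Fix the list one position at a time, each time minimizing the conditional expectation of $\sum_\sigma\|K^\sigma X_\cP K^\sigma\|_F^2$.
\end{enumerate}
Each choice in the first stage is at least as good as the one in Proposition~\ref{prop:main}, and the second stage ends with a value no larger than the mean in Lemma~\ref{lem:finish}. So the existence proof applies to the output. The bias $f$ is used only in the analysis and is never computed.

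\subsection{Bit complexity}

At any given step, all the numbers involved lie in the field generated by $\sqrt p$, $\sqrt q$, $\alpha$, and roots of bounded order of $N$, $\ell-c$ and $\bl-c$. Its degree is bounded by an absolute constant. Exact arithmetic and comparison in such a field take time polynomial in the bit length.

The bit length of $K^\sigma$ does not build up from step to step. A Schur complement of a Schur complement is again a Schur complement. So the current $K^\sigma$ can be computed from $K_0^\sigma$ by one elimination of the orthogonal complement of $V_S$ in $V_\Omega$. That subspace has a basis of integer vectors with entries at most $N$. By Cramer's rule, the entries of $K^\sigma$ have bit length $O_{c,d}(N^{C_2})$ for an absolute constant $C_2$. Admissibility and $\Phi'$ can then be evaluated within a bound of the same form.

In the second stage, the objective is a quadratic polynomial in the entries of $X_\cP$. The conditional expectation of each monomial is found by summing over the positions of at most four stubs in the list. Each stage has at most $N$ steps, so the total cost is $O_{c,d}(N^{C_0})$ with $C_0$ absolute. This completes the proof of Theorem~\ref{thm:main}.

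\section{Appendix: Tools from linear algebra and probability}

The first tool is Haynsworth's inertia formula, which follows from block Gaussian elimination.

\begin{lemma}\label{lem:inertia}
If $M=\left(\begin{smallmatrix}M_{11}&M_{12}\\M_{21}&M_{22}\end{smallmatrix}\right)$ is real symmetric and $M_{11}$ is invertible, then the inertia of $M$ is the sum of the inertias of $M_{11}$ and of $M_{22}-M_{21}M_{11}^{-1}M_{12}$.
\end{lemma}

The second computes the averages used in Section~\ref{sec:bound}.

\begin{lemma}\label{lem:average}
Let $M,M'$ be $S\times S$ matrices with zero row and column sums. Let the entries of $E$ be uniform on $S$ and $4$-wise independent. Then $\E\tr(XM_E)=0$, and
\begin{align*}
\E\big[\tr(XM_E)\tr(XM'_E)\big]&=c\,\big(\tr(MM')+\tr(M^TM')\big)/\ell^2,\\
\E\tr(XM_EXM'_E)&=c\av M\av{M'}+O\big(\|M\|_F\|M'\|_F/\ell^2\big).
\end{align*}
\end{lemma}

\begin{proof}
For $i\ne j$, the entry $M_{a_ia_j}$ has $L^2$ norm $\|M\|_F/\ell$, and it has mean zero given either $a_i$ or $a_j$. This proves the first claim. It also shows that, in the second, only equal pairs $\{i,j\}$ contribute, and we have $\sum_{i\ne j}X_{ij}^2=c$.

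For the third claim, split $M_E$ and $M_E'$ into diagonal and off-diagonal parts. The two diagonal parts give $\sum_{i\ne j}X_{ij}^2\av M\av{M'}$. A mixed term involves $M_{a_ja_l}M'_{a_ia_i}$ with $i,j,l$ distinct, or the same with $M$ and $M'$ exchanged, and so has mean zero. Cauchy--Schwarz bounds the product of the two off-diagonal parts.
\end{proof}

The last is a variant of the usual polynomial construction of limited independence, valid for any modulus.

\begin{lemma}\label{lem:fourwise}
For every $\ell$ there is an explicit sample space of size $O_c(\ell^4)$ carrying $c$ uniform, $4$-wise independent elements of $\Z_\ell$.
\end{lemma}

\begin{proof}
For $c\le4$ take all tuples. Otherwise let $Q=\prod_{1\le i<j\le c}(j-i)$ and
\[
a_i=u_0+u_1i+u_2i^2+u_3i^3+r_i\pmod\ell .
\]
Here the $u_j$ are uniform in $\Z_\ell$, the $r_i$ are uniform in $\{0,\dots,Q-1\}$, and all are independent. Fix four indices. The polynomial parts are uniform on a subgroup $G\le\Z_\ell^4$. This subgroup contains $Q\Z_\ell^4$, because the Vandermonde determinant of the four indices divides $Q$. Hence $\Z_\ell^4/G$ is a quotient of $\Z_Q^4$, and the four $r_i$ are uniform modulo $G$. So the sum is uniform on $\Z_\ell^4$.
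\end{proof}

\end{document}
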